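\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\gap}{\operatorname{gap}}

\title{Shattering Determines the Error of Pure Differential Privacy\\ up to Polylogarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately $k$ arbitrary real-valued queries can be answered simultaneously under pure differential privacy. For linear queries, the optimal error is known up to polylogarithmic factors [Hardt and Talwar, 2010; Nikolov, Talwar and Zhang, 2013]. For nonlinear queries, such as the optimal values of graph problems, bounds have been found one problem at a time.

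We show that a single obstruction accounts for the error of every set of queries: some $D$ of them can be pushed up or down independently, by $\alpha$ each, using datasets within distance $O(D/\eps)$ of the input. This forces error $\alpha$. We give an $\eps$-DP algorithm that matches this bound on every input, up to polylogarithmic factors in the error and in $\eps$, and we show that a logarithmic loss is unavoidable. For the maximum norm, this answers a question of Boedihardjo, Strohmer and Vershynin. As an application, all-pairs min cut values in graphs with polynomially bounded weights can be released with error $\operatorname{polylog}(n)/\eps$. Our algorithm is not computationally efficient.
\end{abstract}

\section{Introduction}

Given a private dataset $x$ and queries $f_1,\dots,f_k$, we want to release all the values $f_i(x)$ with differential privacy and small maximum error. When the queries are linear, the problem is well understood. Packing and discrepancy arguments give lower bounds, and these are tight up to polylogarithmic factors for every set of queries \cite{HT10,BDKT12,MN12,NTZ13}. The matching algorithms use linearity in an essential way: the effect of changing the data is the same at every dataset, so one noise distribution hides it everywhere.

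Many queries of interest are not linear. Aamand, Chen, Dalirrooyfard, Mitrovi\'c, Silwal and Xu \cite{ACDMSX26} recently considered the min $s$-$t$ cut values of an $n$-vertex graph. Releasing the cuts themselves costs error $\tilde\Theta(n)$ \cite{DMN23,ACD25}. For the values alone they obtained error $\tilde O(\sqrt n)$ with approximate DP, proved a lower bound of $\Omega(\log^{3/2}n)$, and asked where the truth lies. Shortest path distances have followed a similar course, with each improvement coming from a new algorithm built on the structure of paths \cite{FLZ26}. Behind these problems is a general question: what property of a set of queries decides how accurately it can be released?

Asi and Duchi \cite{AD20} showed that for a single query the answer is, up to logarithmic factors, the local modulus of continuity. Boedihardjo, Strohmer and Vershynin \cite{BSV24} posed the question for general metric spaces. They proved that packing numbers give the answer when error is measured in the privacy metric itself or in an ultrametric, and asked whether this holds in general, perhaps up to logarithmic factors. The maximum norm falls under neither case.

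In this work, we answer the question for the maximum error of arbitrary queries under pure DP. Let $d$ be the distance between datasets, for example the number of neighboring steps needed to turn one into the other. Write $f=(f_1,\dots,f_k)$.

\begin{definition}[Shattering radius]\label{def:sh}
A set $I\subseteq[k]$ is \emph{shattered with margin $\alpha$} by datasets $(x_\sigma)_{\sigma\in\{\pm1\}^I}$ if there are thresholds $\theta_i$ such that $\sigma_i(f_i(x_\sigma)-\theta_i)\ge\alpha$ for all $\sigma$ and all $i\in I$. The \emph{shattering radius} $\sh_\eps(x)$ is the supremum of all $\alpha$ for which some nonempty $I$ is shattered with margin $\alpha$ by datasets within distance $|I|/\eps$ of $x$.
\end{definition}

This is a local form of the fat-shattering dimension, which Roth \cite{Rot10} related to the private release of linear queries. It gives a lower bound by a standard argument. If $\alpha<\sh_{8\eps}(x)$, then every $\eps$-DP algorithm has error at least $\alpha$, with probability more than $1/4$, on one of the shattering datasets near $x$ (Theorem~\ref{thm:lower}). Our main result is that there is essentially no other lower bound.

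\begin{theorem}\label{thm:main}
Let $\X$ be any metric space of datasets and $f\colon\X\to[-M,M]^k$ any function. Let $\eps>0$, $\beta\in(0,1)$, $\alpha_0\in(0,M]$ and $\ell=\log\frac{4kM}{\alpha_0\beta}$. There is an $\eps$-DP algorithm which on every input $x$ outputs $y$ such that, with probability at least $1-\beta$,
\[
\|y-f(x)\|_\infty\le C\ell^2\max\left\{\alpha_0,\ \sh_{\eps/(C\ell^{10})}(x)\right\}.
\]
Here $C$ is an absolute constant. If the queries have sensitivity one, then no bound on their range is needed, and the statement holds with $\alpha_0=1/\eps$ and $\ell=\log(4k/\beta)$.
\end{theorem}

The loss does not depend on the size of the dataset or of the data universe. The guarantee holds input by input, so the algorithm is also nearly optimal on the easy inputs of a hard problem. The same bound holds in terms of the packing numbers of \cite{BSV24} (Proposition~\ref{prop:fixed}). This answers their question for the maximum norm, with logarithms appearing in both the error and the privacy parameter. These logarithms cannot all be removed (Proposition~\ref{prop:gap}). The theorem also implies that answering three quarters of every subset of the queries is nearly as hard as answering all of them (Corollary~\ref{cor:boost}).

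Theorem~\ref{thm:main} reduces the existence of a private algorithm to a counting problem that does not mention privacy. We solve this counting problem for min cuts.

\begin{theorem}\label{thm:cuts}
Let $\eps,\beta\in(0,1)$ and $W\ge1$. There is an $\eps$-DP algorithm, in the edge-neighboring model, which for any $n$-vertex graph with weights in $[0,W]$ outputs the min cut values of all pairs with error $O(\log^{14}(2nW/\beta)/\eps)$, with probability at least $1-\beta$.
\end{theorem}

For polynomially bounded weights, this closes the gap left in \cite{ACDMSX26} up to the exponent of the logarithm, and it does so with pure DP. The algorithm of \cite{ACDMSX26} keeps two advantages: it runs in polynomial time, and its error does not depend on $W$.

\paragraph{Techniques.}
The natural approach runs the exponential mechanism on a net of the possible answer vectors. It fails because $2^{\Omega(k)}$ net points can lie close to a single true answer. We instead answer a random subset of the queries and double this subset $\log k$ times. If nearby datasets cannot shatter many queries, then the answers released so far nearly determine the next batch, for all datasets in a large ball around the input. The next batch therefore depends only weakly on the input and is cheap to release. To keep the error from doubling with each batch, we fit the released answers by least squares over \emph{mixtures} of datasets. Convexity plays the same role here as in agnostic regression \cite{LBW96} and in the projection mechanism \cite{NTZ13}. This answers most of the queries. We correct the others with group tests on an expander, in the style of the decoder of Sipser and Spielman \cite{SS96}.

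\paragraph{Open Problems.}
Our exponents are not optimized, and the right ones are unknown. Our sampling argument is specific to the maximum norm, and we do not know whether a polylogarithmic loss suffices for every norm. It would also be interesting to find a comparable characterization for approximate DP, which might settle the error of all-pairs distances. That error is currently between $\tilde\Omega(n^{1/4})$ and $n^{1/3+o(1)}$ \cite{FLZ26}.

\section{Preliminaries}

Datasets form a metric space $(\X,d)$, and $B(x,r)$ denotes the closed ball of radius $r$ around $x$. Logarithms are in base two unless written $\ln$.

\begin{definition}[Differential privacy]
An algorithm $\A$ is \emph{$\eps$-DP} if $\Pr[\A(x)\in O]\le e^{\eps d(x,x')}\Pr[\A(x')\in O]$ for all $x,x'\in\X$ and all sets $O$ of outcomes.
\end{definition}

When $d$ is the shortest path metric of a neighboring relation, this is the usual definition. Privacy parameters add under adaptive composition. We say that $f$ has \emph{sensitivity one} if $\|f(x)-f(x')\|_\infty\le d(x,x')$ for all $x,x'$.

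\begin{lemma}[Exponential mechanism \cite{MT07}]\label{lem:em}
Let $Z$ be finite, and let $c(x,z)$ be $\tau$-Lipschitz in $x$ for every $z\in Z$. Sampling $z$ with probability proportional to $e^{-\eps c(x,z)/(2\tau)}$ is $\eps$-DP. With probability at least $1-\beta$, the sample satisfies $c(x,z)\le\min_{z'}c(x,z')+\frac{2\tau}{\eps}\ln\frac{|Z|}{\beta}$.
\end{lemma}

\paragraph{Regular datasets.}
We work with a pointwise version of the entropic scale of \cite{BSV24}.

\begin{definition}
A dataset $x$ is \emph{$(\eta,\alpha)$-regular} for $f$ if for every $r\ge0$, every subset of $f(B(x,r))$ whose pairwise $\ell_\infty$ distances exceed $\alpha$ has at most $e^{\eta r}$ elements.
\end{definition}

Three consequences are immediate. First, $f(B(x,r))$ has an $\alpha$-net of size at most $e^{\eta r}$. Second, $\|f(x')-f(x)\|_\infty\le\alpha$ whenever $d(x,x')\le1/(2\eta)$. Third, if $\phi$ is $L$-Lipschitz in the maximum norm, then $x$ is $(\eta,L\alpha)$-regular for $\phi\circ f$. Regularity is tied to shattering by the following theorem.

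\begin{theorem}[\cite{ABCH97}]\label{thm:abch}
There is a constant $C_0$ with the following property. If $N\ge2$ points of $[-M,M]^k$ have pairwise $\ell_\infty$ distances greater than $\alpha$, then they shatter some $D\ge1$ coordinates with margin $\alpha/C_0$, where $\ln N\le C_0D\log^2(4kM/\alpha)$.
\end{theorem}

\begin{corollary}\label{cor:regular}
In the setting of Theorem~\ref{thm:main}, let $\alpha\ge\alpha_0$ and $\alpha>C_0\sh_{\eta/(C_0\ell^2)}(x)$. Then $x$ is $(\eta,\alpha)$-regular for $f$.
\end{corollary}
\begin{proof}
Otherwise some $f(B(x,r))$ contains $N>e^{\eta r}$ points at pairwise distances greater than $\alpha$. They shatter $D$ queries with margin $\alpha/C_0$, and $r<(\ln N)/\eta\le C_0\ell^2D/\eta$. This contradicts the bound on the shattering radius.
\end{proof}

Finally, we need lossless expanders. We include the standard proof in Appendix~\ref{app:exp}.

\begin{lemma}\label{lem:exp}
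Let $C_1=2^{33}$, let $k,s\ge1$ be integers, and let $L\ge\log(4k)$ be an integer. There is a bipartite graph with left side $[k]$, left degree $L$ and $C_1sL$ right vertices, in which every $A\subseteq[k]$ with $|A|\le2s$ has a neighborhood of size $|\Gamma(A)|\ge\frac{15}{16}L|A|$.
\end{lemma}

\section{Algorithm for DP Release of Arbitrary Queries}

In this section we prove Theorem~\ref{thm:main}. Most of the work goes into the case where the target accuracy is known in advance.

\begin{proposition}\label{prop:fixed}
There is a constant $C$ such that, in the setting of Theorem~\ref{thm:main}, the following holds for every $\alpha\ge\alpha_0$. There is an $\eps$-DP algorithm which, on every $x$ that is $(\eps/(C\ell^8),\alpha)$-regular for $f$, has error at most $C\ell^2\alpha$ with probability at least $1-\beta$.
\end{proposition}

Note that privacy holds on all inputs. Regularity is used only for accuracy.

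\paragraph{Answering most queries.}
Consider queries $q\colon\X\to[0,1]^p$. For $I\subseteq[p]$ write $\|u\|_I^2=\frac1{|I|}\sum_{i\in I}u_i^2$, and let $\|u\|_\emptyset=0$. A \emph{mixture} is a finitely supported distribution $\pi$ on $\X$. We write
\[
q(\pi)=\E_{x'\sim\pi}\,q(x'),\qquad d(x,\pi)=\E_{x'\sim\pi}\,d(x,x').
\]
A \emph{random half} of a set of even size is obtained by splitting the set into pairs in a fixed way and keeping one uniformly random element of each pair, independently. The next lemma says that a mixture near $x$ which agrees with $x$ on a random half also agrees with it on the whole set.

\begin{lemma}\label{lem:half}
Let $x$ be $(\eta,\gamma)$-regular for $q$, where $\gamma\le1$. Let $I$ be a random half of a set $I'\subseteq[p]$ of size $N$, and let $\tau>0$. With probability at least $1-\beta$, every mixture $\pi$ satisfies
\begin{equation}\label{eq:half}
\|q(\pi)-q(x)\|_{I'}^2\le\|q(\pi)-q(x)\|_I^2+\tau\,d(x,\pi)+\kappa,
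\end{equation}
where $\kappa=2\gamma+\frac{8\eta\Lambda}{\tau N}$ and $\Lambda=2+\ln(1/\beta)$.
\end{lemma}
\begin{proof}
For a vector $u$, let $\gap(u)$ be its average over $I'$ minus its average over $I$. This equals $\frac1N\sum\pm(u_i-u_{i'})$, where the sum is over the pairs $\{i,i'\}$ and the signs are independent and uniform. So $|\gap(u)|\le\|u\|_\infty$. If $\|u\|_\infty\le1$, Hoeffding's inequality gives $\Pr[\gap(u)>s]\le e^{-Ns^2/4}$.

Let $a(x')=q(x')-q(x)\in[-1,1]^p$, and let $\odot$ denote the entrywise product. For each integer $t\ge1$, fix a $\gamma$-net of $a(B(x,t/(2\eta)))$ of size at most $e^{t/2}$. With probability at least $1-\sum_te^t\cdot e^{-2t}\beta\ge1-\beta$, all $t$ and all $u,u'$ in the $t$-th net satisfy
\[
\gap(u\odot u')\le2\sqrt{(2t+\ln(1/\beta))/N}\le2\sqrt{t\Lambda/N}.
\]
Assume this event. Take any $x',x''$ and let $r=\max\{d(x,x'),d(x,x'')\}$. If $r\le1/(2\eta)$, then $\gap(a(x')\odot a(x''))\le\gamma^2\le\gamma$. Otherwise $t=\lceil2\eta r\rceil\le4\eta r$, and passing to the $t$-th net gives
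\[
\gap(a(x')\odot a(x''))\le2\gamma+4\sqrt{\eta r\Lambda/N}\le2\gamma+\frac{8\eta\Lambda}{\tau N}+\frac{\tau r}2.
\]
In both cases the left side is at most $\kappa+\frac\tau2(d(x,x')+d(x,x''))$. Since $\gap$ is linear, averaging over independent $x',x''\sim\pi$ gives \eqref{eq:half}.
\end{proof}

\begin{lemma}\label{lem:most}
For every $\zeta\in(0,1)$ there is $c>0$ such that the following holds. Let $p=2^J$, $q\colon\X\to[0,1]^p$, $\eps>0$, $\beta\in(0,1)$ and $\ell\ge\max\{2,J+1,\ln(1/\beta)\}$. There is an $\eps$-DP algorithm which, on every $x$ that is $(c\eps/\ell^6,c/\ell)$-regular for $q$, outputs $y$ with $\|y-q(x)\|_{[p]}^2\le\zeta$ with probability at least $1-\beta$.
\end{lemma}
\begin{proof}
Let $\delta=\zeta/(60\ell^2)$, and let $Y\subseteq[0,1]$ be the uniform grid with spacing $1/\lceil\delta^{-1/2}\rceil$. Let $\tau_j=c_1\eps/(2^j\ell^4)$, where $c_1$ is a small constant depending on $\zeta$.

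The algorithm sets $I_J=[p]$, lets $I_{j-1}$ be a random half of $I_j$ for $j=J,\dots,1$, and sets $I_{-1}=\emptyset$. For $j=0,\dots,J$ it then releases a vector $y^j\in Y^{I_j}$ as follows. Define
\[
\Phi_j(x,\pi)=\|q(\pi)-y^{j-1}\|_{I_{j-1}}^2+\tau_j\,d(x,\pi),\qquad
c_j(x,z)=\inf_\pi\left\{\Phi_j(x,\pi)+\|q(\pi)-z\|_{I_j}^2\right\},
\]
and choose $y^j$ by the exponential mechanism with cost $c_j$ and privacy parameter $\eps/\ell$. The output is $y^J$. The input enters $c_j$ only through $\tau_jd(x,\pi)$, so $c_j$ is $\tau_j$-Lipschitz in $x$. There are at most $\ell$ steps, so the algorithm is $\eps$-DP.

Now let $x$ be regular, with $\eta=c\eps/\ell^6$ and $\gamma=c/\ell$. We apply Lemmas~\ref{lem:em} and~\ref{lem:half} at every step with failure probability $\beta/(2\ell)$, and assume that none of them fails. The excess cost of $y^j$ is at most
\[
\frac{2\tau_j\ell}{\eps}\left(2^j\ln|Y|+\ln\frac{2\ell}{\beta}\right)=O_\zeta(c_1/\ell^2),
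\]
which is at most $\delta/2$ for small enough $c_1$. In Lemma~\ref{lem:half} with $\tau=\tau_j$ and $N=2^j$ we have $\kappa=O(c/(c_1\ell))$. So for small enough $c$, inequality \eqref{eq:half} holds for $(I',I)=(I_j,I_{j-1})$ with $\kappa=\zeta/(20\ell)$. It also holds for $j=0$. Indeed, Markov's inequality bounds each entry of $q(\pi)-q(x)$ in absolute value by $\gamma+2\eta\,d(x,\pi)$, and we may assume $\gamma\le\kappa$ and $2\eta\le\tau_0$.

Let $E_j=\|y^j-q(x)\|_{I_j}^2$ and $E_{-1}=0$. Fix $j$, and write $\Phi(\pi)=\Phi_j(x,\pi)$ and $\Phi^*=\inf_\pi\Phi(\pi)$. Rounding to the grid shows that $\min_zc_j(x,z)\le\Phi^*+\delta/4$. Hence some mixture $\pi$ has $\Phi(\pi)+\|q(\pi)-y^j\|_{I_j}^2\le\Phi^*+\delta$. In particular,
\[
\Phi(\pi)\le\Phi^*+\delta\qquad\text{and}\qquad\|q(\pi)-y^j\|_{I_j}^2\le\delta.
\]
Let $a=q(\pi)-q(x)$ and $\theta=1/(2\ell)$. Let $\pi'$ be the mixture that puts mass $\theta$ on $x$ and follows $\pi$ otherwise. Expanding the square,
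\[
\Phi(\pi)-\delta\le\Phi(\pi')=(1-\theta)\Phi(\pi)+\theta E_{j-1}-\theta(1-\theta)\|a\|_{I_{j-1}}^2.
\]
We rearrange and use $\Phi(\pi)\ge\tau_jd(x,\pi)$ to get
\[
(1-\theta)\|a\|_{I_{j-1}}^2+\tau_jd(x,\pi)\le E_{j-1}+\delta/\theta.
\]
By \eqref{eq:half}, it follows that $\|a\|_{I_j}^2\le(E_{j-1}+\delta/\theta)/(1-\theta)+\kappa$. Since $\theta\le1/4$,
\[
E_j\le(1+\theta)\|a\|_{I_j}^2+(1+1/\theta)\delta\le(1+3\theta)E_{j-1}+3\delta/\theta+2\kappa.
\]
After at most $\ell$ steps this gives $E_J\le e^{3/2}\ell(6\ell\delta+2\kappa)=e^{3/2}\zeta/5<\zeta$.
\end{proof}

\paragraph{Answering all queries.}
Next we use Lemma~\ref{lem:most} to find the sign of every query whose value is far from zero. We keep a guess for each sign, and halve the number of badly wrong guesses in each round.

\begin{lemma}\label{lem:sign}
There is $c>0$ such that the following holds. Let $g\colon\X\to\R^k$, $R,\eps>0$, $\beta\in(0,1)$ and $\ell\ge\log(4k/\beta)$. There is an $\eps$-DP algorithm which, on every $x$ that is $(c\eps/\ell^7,cR/\ell^2)$-regular for $g$, outputs $\sigma\in\{\pm1\}^k$ such that with probability at least $1-\beta$ we have $\sigma_ig_i(x)\ge-R/2$ for all $i$.
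\end{lemma}
\begin{proof}
Let $T=\lceil\log k\rceil$ and $\omega=R/(2T+2)$. Let $L$ be the least power of two that is at least $\log(4k)$. Start with any $\sigma$, and write $v_i(x)=-\sigma_ig_i(x)$ for the current $\sigma$.

In round $t=0,\dots,T$, let $s=2^{T-t}$ and take the expander of Lemma~\ref{lem:exp}. For each right vertex $b$, let $q_b(x)$ be the number
\[
\max_{i\in\Gamma(b)}\frac{v_i(x)-t\omega}{\omega}
\]
clipped to $[0,1]$, with $q_b=0$ if $b$ is isolated. Run Lemma~\ref{lem:most} on $q$ with $\zeta=1/(32C_1)$, privacy parameter $\eps/(T+1)$ and failure probability $\beta/(T+1)$. Let $y$ be the output. Flip $\sigma_i$ for every $i$ such that at least half of its neighbors $b$ have $y_b\ge1/2$.

By composition the algorithm is $\eps$-DP. Whatever the current $\sigma$ is, $q$ is a $(1/\omega)$-Lipschitz function of $g$. So for small enough $c$, the input is regular enough for Lemma~\ref{lem:most}, applied with a constant multiple of $\ell$. Assume that all calls succeed. In a given round, let $Z$ be the set of right vertices with $|y_b-q_b(x)|\ge1/2$. Then $|Z|\le4\zeta C_1sL=sL/8$.

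We claim that at the start of round $t$, the set $A=\{i:v_i(x)>t\omega\}$ has size at most $s$. This is clear for $t=0$. Let $A'=\{i:v_i(x)>(t+1)\omega\}$, computed after the flips of round $t$. An element $i\in A'$ is of one of two kinds.
\begin{itemize}
\item If $i$ was not flipped, then $i\in A$ and all its neighbors have $q_b(x)=1$. More than half of them have $y_b<1/2$, and these lie in $Z$.
\item If $i$ was flipped, then $v_i(x)$ was negative, so $i\notin A$. At least half of its neighbors have $y_b\ge1/2$. These lie in $\Gamma(A)\cup Z$, because $q_b(x)=0$ outside $\Gamma(A)$.
\end{itemize}
Suppose that $|A'|>s/2$, and pick $F\subseteq A'$ with $s/2<|F|\le s$. We count $\Gamma(A\cup F)$ by taking $Z$ first, then the neighbors of $A$, and then the neighbors of $F\setminus A$. Each element of $F$ contributes at most $L/2$ new vertices. Therefore
\[
\tfrac{15}{16}L|A\cup F|\le|\Gamma(A\cup F)|\le\tfrac18sL+L|A\cup F|-\tfrac12L|F|.
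\]
Since $|A\cup F|\le2s$, this gives $|F|\le s/2$, a contradiction. So $|A'|\le s/2$, which proves the claim. In the last round $s=1$, so $A'$ is empty and $v_i(x)\le(T+1)\omega=R/2$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
We maintain a vector $y$ and a number $R$ with $\|f(x)-y\|_\infty\le R$, starting from $y=0$ and $R=M$. While $R>C\ell^2\alpha$, we run Lemma~\ref{lem:sign} on $g=f-y$, and replace $y$ by $y+\frac R4\sigma$ and $R$ by $\frac34R$. If the call succeeds, then $\sigma_ig_i(x)\in[-R/2,R]$ for all $i$, so the invariant is preserved.

There are $O(\ell)$ calls, and we divide $\eps$ and $\beta$ evenly among them. Each call then needs $x$ to be $(\Omega(\eps/\ell^8),\Omega(R/\ell^2))$-regular for $f$. This holds for large enough $C$.
\end{proof}

We can now prove our main result. It only remains to choose $\alpha$ privately.

\begin{proof}[Proof of Theorem~\ref{thm:main} for bounded queries]
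Let $\eta=\Theta(\eps/\ell^8)$ be the value that Proposition~\ref{prop:fixed} requires for parameters $\eps/2$ and $\beta/2$. We may take the constant in $\eta$ as small as we like. Let $\alpha_i=2^i\alpha_0$ for $i=0,\dots,m$, where $m=O(\ell)$ is the first index with $\alpha_m\ge2M$. Let $\Delta=(\ln2)/\eta$. Let $b_i(x)$ be the minimum of $\Delta$ and the distance from $x$ to the set of datasets that are not $(\eta,\alpha_i)$-regular, and let $b_{-1}=0$. Each $b_i$ is $1$-Lipschitz, and $b_i(x)$ is nondecreasing in $i$.

The algorithm picks $i$ by the exponential mechanism, with privacy parameter $\eps/2$ and cost $-\min\{b_i(x),\Delta-b_{i-1}(x)\}$. It then runs Proposition~\ref{prop:fixed} with $\alpha=\alpha_i$. This is $\eps$-DP.

Let $i^*\le m$ be the first index for which $x$ is $(\eta/2,\alpha_{i^*})$-regular. By Corollary~\ref{cor:regular},
\[
\alpha_{i^*}=O\left(\max\{\alpha_0,\sh_{\eta/(2C_0\ell^2)}(x)\}\right).
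\]
We claim that $b_{i^*}(x)=\Delta$. Let $d(x,x')\le\Delta$, and suppose that $f(B(x',r))$ contains $N\ge2$ points at pairwise distances greater than $\alpha_{i^*}$. Then $\ln N\le\frac\eta2(r+\Delta)\le\frac{\eta r}2+\frac{\ln N}2$, so $N\le e^{\eta r}$. Thus $x'$ is $(\eta,\alpha_{i^*})$-regular, as claimed.

It follows that the first index $i$ with $b_i(x)\ge\Delta/2$ has cost at most $-\Delta/2$. Since $\Delta/2>\frac4\eps\ln\frac{2(m+1)}\beta$, the chosen index $i$ has negative cost with probability at least $1-\beta/2$. In that case $b_i(x)>0$, so $x$ is $(\eta,\alpha_i)$-regular. Also $b_{i-1}(x)<\Delta$, so $i\le i^*$. By Proposition~\ref{prop:fixed}, the error is $O(\ell^2\alpha_{i^*})$ except with further probability $\beta/2$.
\end{proof}

\paragraph{Handling unbounded queries.}
Suppose that $f$ has sensitivity one. We first release a vector $y^0$ by adding Laplace noise of scale $2k/\eps$ to each query, which is $(\eps/2)$-DP. With probability at least $1-\beta/2$, its error is at most $M=\frac{2k}\eps\ln\frac{2k}\beta$. We then apply the bounded case to $f-y^0$ clipped to $[-M,M]^k$, with parameters $\eps/2$, $\beta/2$ and $\alpha_0=1/\eps$. Shifting and clipping do not increase the shattering radius, and $\log(kM/(\alpha_0\beta))=O(\log(4k/\beta))$. This completes the proof of Theorem~\ref{thm:main}.

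\section{Application to All-Pairs Min-Cut Values}

In this section we prove Theorem~\ref{thm:cuts}. Datasets are graphs on a vertex set $V$ of size $n$ with weights in $[0,W]$, and $d$ is the $\ell_1$ distance between weight vectors. Edge-neighboring graphs are at distance at most one. We write $w_G(X)$ for the value of the cut $(X,V\setminus X)$, and $\lambda_G(u,v)$ for the min cut value between $u$ and $v$. Let $\ell=\log(4nW)$. We establish regularity by a compression argument.

\begin{proposition}\label{prop:compress}
Let $1\le\alpha\le r\le n^2W$. Every graph $G\in B(G_0,r)$ can be encoded in $O(\ell^4r/\alpha)$ bits so that a decoder who knows $G_0$, $r$ and $\alpha$ recovers every value $\lambda_G(u,v)$ within $9\alpha$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
Let $\eta\le1$, and let $\alpha=C\ell^4/\eta$ for a large constant $C$. We claim that every $G_0$ is $(\eta,18\alpha)$-regular. For $r<\alpha$, each value varies by at most $2\alpha$ over $B(G_0,r)$. For $\alpha\le r\le n^2W$, graphs whose values differ by more than $18\alpha$ have different encodings, and there are at most $e^{\eta r}$ encodings. For larger $r$ the ball no longer grows. Now apply Proposition~\ref{prop:fixed} with $k\le n^2$, $M=nW$, $\alpha_0=1$ and $\eta=\Theta(\eps/\log^8(4nW/\beta))$.
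\end{proof}

For $S\subseteq U\subseteq V$, let $\lambda_G^U(S)=\min\{w_G(X):X\cap U=S\}$. A set $K$ is \emph{$\tau$-connected} in $H$ if $\lambda_H(u,v)\ge\tau$ for all distinct $u,v\in K$. The relation $\lambda_H(u,v)\ge\tau$ is transitive. We use two known facts.
\begin{itemize}
\item \emph{Gomory--Hu trees} \cite{GH61}. For every $K\subseteq V$ there is a rooted tree on $K$ with the following property. If $S_e$ is the set of vertices below the edge $e$ and $\lambda_e=\lambda_G^K(S_e)$, then $\lambda_G(u,v)$ is the least $\lambda_e$ on the path between $u$ and $v$. For each pair we fix an edge attaining this minimum and call it the \emph{bottleneck}.
\item \emph{Cut counting} \cite{Kar00,CT23}. If $K$ is $\tau$-connected in $H$ and $t\ge1$, then at most $n^{O(t)}$ sets $S\subseteq K$ have $\lambda_H^K(S)\le t\tau$. So a decoder who knows $H$ and $K$ can be sent $S$ in $O(\ell(1+\lambda_H^K(S)/\tau))$ bits. Cut counting was first used for private min cuts in \cite{GLMRT10}.
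\end{itemize}

The first lemma shows that the difference between two graphs behaves like a mass distributed over the terminals. Its proof uses the uncrossing argument behind isolating cuts \cite{LP20}.

\begin{lemma}\label{lem:mass}
Let $G,H$ be graphs with $d(G,H)=R$, let $U\subseteq V$, and let $\phi=\lambda_G^U-\lambda_H^U$. There is a function $m\colon2^U\to[0,2R]$ with $m(\emptyset)=0$ such that
\begin{enumerate}
\item $m(S)+m(S')\le m(S\cup S')$ for disjoint $S,S'$;
\item $|\phi(S')-\phi(S)|\le m(S')-m(S)$ for $S\subseteq S'$. In particular, $|\phi(S)|\le m(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G_t=(1-t)H+tG$, and let $X_t(S)$ be the inclusion-minimal set attaining $\lambda_{G_t}^U(S)$. If $S\subseteq S'$, then submodularity gives $X_t(S)\subseteq X_t(S')$. If $S$ and $S'$ are disjoint, then the inequality $w(X\setminus X')+w(X'\setminus X)\le w(X)+w(X')$ shows that $X_t(S)$ and $X_t(S')$ are disjoint. Define
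\[
m(S)=\int_0^1\sum_{v\in X_t(S)}\sum_{e\ni v}|w_G(e)-w_H(e)|\,dt.
\]
The first property follows. The function $t\mapsto\lambda_{G_t}^U(S)$ is a minimum of finitely many linear functions, so $\phi(S)=\int_0^1(w_G-w_H)(X_t(S))\,dt$. An edge that crosses exactly one of two nested cuts has an endpoint in their difference, which gives the second property.
\end{proof}

Next we treat a set of terminals that is well connected in a graph known to the decoder.

\begin{lemma}\label{lem:connected}
Let $K$ be $\alpha$-connected in $H$, where $\alpha\ge1$. Let $R=d(G,H)$ satisfy $\alpha\le R\le2^{O(\ell)}$, and suppose that $\lambda_G(u,v)\le\min\{\lambda_H(u,v)+5\alpha,\ nW+4\alpha\}$ for all distinct $u,v\in K$. Then $O(\ell^2R/\alpha)$ bits let a decoder who knows $H$ and $K$ recover these values within $5\alpha$.
\end{lemma}
\begin{proof}
Let $T$ be a Gomory--Hu tree of $G$ on $K$. The decoder's estimate for a pair $(u,v)$ is the minimum of $\lambda_H(u,v)$ and of further bounds described below. All of these are at least $\lambda_G(u,v)-5\alpha$. Call the pair \emph{settled} once its estimate is at most $\lambda_G(u,v)+2\alpha$.

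The encoding proceeds through the scales $\tau=\alpha,2\alpha,4\alpha,\dots$. At the start of scale $\tau$, the following invariant holds.
\begin{itemize}
\item The decoder knows disjoint sets $K_1,K_2,\ldots\subseteq K$, each $\tau$-connected in $H$. Every unsettled pair lies in one of them.
\item There is a set $\M$ of $O(R/\alpha)$ tree edges, each of value less than $\tau+5\alpha$. Each $K_i$ lies inside one component of $T-\M$, and different sets lie in different components.
\end{itemize}
Initially $K_1=K$ and $\M=\emptyset$. At scale $\tau$, call a tree edge \emph{low} if $\lambda_e<2\tau+5\alpha$, and \emph{high} otherwise. Let $U=\bigcup_iK_i$, take $m$ and $\phi$ from Lemma~\ref{lem:mass}, and write $U_e=S_e\cap U$. If $u,v\in U$ have bottleneck $e$, then $U_e$ separates them and $\lambda_G^U(U_e)=\lambda_G(u,v)$. If moreover $m(U_e)<\alpha$, then $\lambda_H(u,v)\le\lambda_G(u,v)+\alpha$, so the pair is already settled.

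\emph{Chains.} Give each tree edge $e$ the level $\lfloor m(U_e)/\alpha\rfloor$. The level of an edge is at least the sum of the levels of its child edges. Hence the edges of positive level split into maximal downward paths of constant level, which we call chains. At the bottom edge of a chain with at most one child chain, the level exceeds the sum of the child levels. These excesses total at most $2R/\alpha$. There are fewer branching chains than leaf chains, so there are at most $4R/\alpha$ chains in all.

On each chain, mark the deepest low edge $a$ and the shallowest low edge $b$, if the chain has a low edge. The edges of the chain that are not between $a$ and $b$ (inclusive) form at most two runs of high edges. Each run lies in one component of the forest of high edges, and we call this component a \emph{core}. Mark the parent edge of every core that has one. Let $\M'$ be the set of marked edges. It consists of $O(R/\alpha)$ low edges.

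\emph{Sending the parts.} The components of $T-(\M\cup\M')$ divide $U$ into $O(R/\alpha)$ parts, each contained in a single $K_i$. Let $P\subseteq K_i$ be a part. Intersecting the cuts of the tree edges that bound its component shows that $\lambda_G^U(P)$ is at most the sum of their values. Each of these values is less than $7\tau$. Moreover $\lambda_H^{K_i}(P)\le\lambda_H^U(P)\le\lambda_G^U(P)+m(P)$. Summing over the parts,
\[
\sum_P\lambda_H^{K_i}(P)\le14\tau|\M\cup\M'|+2R=O(\tau R/\alpha).
\]
By cut counting, all parts can be sent in $O(\ell R/\alpha)$ bits. Within the same budget we send the rooted tree obtained by contracting the components. The decoder now knows $U_e$ for every marked edge $e$.

\emph{Settling the chains.} For each chain with a low edge, we name $a$ and $b$ and send $\phi(U_a)$ to within $\alpha$. Every $S$ with $U_a\subseteq S\subseteq U_b$ satisfies $|\phi(S)-\phi(U_a)|\le m(U_b)-m(U_a)<\alpha$. So the decoder can compute $\lambda_G^U(S)$ within $2\alpha$, and it uses the result as a bound for all pairs of $U$ that $S$ separates. This settles every pair of $U$ whose bottleneck lies between $a$ and $b$.

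\emph{The next scale.} A pair that is still unsettled has its bottleneck in a core $Q$. Its whole tree path is then high, so both of its vertices lie in $Q\cap U$. For each core with $Q\cap U\neq\emptyset$, we name a vertex $z\in Q\cap U$. All edges of $\M\cup\M'$ are low, so $Q\cap U$ lies in one part $P$. The decoder forms the set $\{z\}\cup\{v\in P:\lambda_H(z,v)\ge2\tau\}$. This set is $2\tau$-connected in $H$, and it contains $Q\cap U$ because $\lambda_H\ge\lambda_G-5\alpha$ on $K$. The tree path between two cores uses the parent edge of one of them. So the new sets and $\M'$ satisfy the invariant for scale $2\tau$.

Once $2\tau\ge nW$ there are no high edges, and all pairs become settled. Thus there are $O(\ell)$ scales, each costing $O(\ell R/\alpha)$ bits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
We first send a graph $H$ that does not underestimate $G$, using the Winnow rule \cite{Lit88}. Let $N=\binom n2$. We maintain $H=G_0+z$, starting with $z_e=r/N$ for every edge, together with a canonically chosen Gomory--Hu tree of $H$ on $V$. While some cut $X$ of this tree has $w_G(X)>w_H(X)+\alpha$, we name $X$ in $O(\ell)$ bits and double $z$ on the edges that cross it.

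Let $\xi_e=\max\{0,w_G(e)-w_{G_0}(e)\}$, so that $\|\xi\|_1\le r$. An update at $X$ requires $\xi(X)>z(X)+\alpha$, where $\xi(X)$ and $z(X)$ are sums over the crossing edges. Let $\Sigma$ be the sum of $\xi(X)$ over the updates so far. Then $\|z\|_1\le r+\Sigma$, and hence
\[
\Sigma=\sum_e\xi_e\log\frac{Nz_e}{r}\le r\log\big(N(1+\Sigma/r)\big).
\]
So $\Sigma=O(\ell r)$, and the process stops after $O(\ell r/\alpha)$ updates. At that point $d(G,H)=O(\ell r)$, and $w_G(X)\le w_H(X)+\alpha$ for every cut $X$ of the tree. In particular, $\lambda_G\le\lambda_H+\alpha$ for all pairs.

Now delete the edges of value less than $\alpha$ from the tree of $H$, and call the components \emph{classes}. Each class is $\alpha$-connected in $H$. A pair in different classes has $\lambda_H<\alpha$ and $\lambda_G<2\alpha$, so the decoder outputs $\lambda_H$ for it.

For a class $K$, let $Z_K$ consist of the vertices outside the subtree rooted at the top of $K$, together with a largest subtree hanging below $K$ if there is one. Then $w_H(Z_K)<2\alpha$ and $w_G(Z_K)<4\alpha$. Let $G_K$ agree with $G$ on the edges that avoid $Z_K$, and with $H$ on all other edges. For $u,v\in K$, both $\lambda_G(u,v)$ and $\lambda_{G_K}(u,v)$ exceed the min cut value in $G-Z_K$ by an amount in $[0,4\alpha]$. So they differ by at most $4\alpha$.

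A vertex lies outside $Z_K$ only if it belongs to $K$ or to a hanging subtree other than the chosen one. This happens for at most $1+\log n$ classes, so $\sum_Kd(G_K,H)=O(\ell^2r)$. If $d(G_K,H)\le\alpha$, the decoder outputs $\lambda_H$ on $K$. Otherwise we name $K$ and apply Lemma~\ref{lem:connected} to $G_K$ and $H$. The total length is $O(\ell^4r/\alpha)$, and the error is at most $9\alpha$.
\end{proof}

\section{Lower Bounds}

In this section we prove the lower bound that Theorem~\ref{thm:main} matches, and we show that the match cannot be exact. The first argument is the usual information-theoretic form of the packing bound \cite{HT10}. It applies to a wider class of algorithms. Call $\A$ \emph{$\eps$-KL-private} if $D_{\mathrm{KL}}(\A(x')\,\|\,\A(x))\le\eps\,d(x,x')$ for all $x,x'$. Every $\eps$-DP algorithm is $\eps$-KL-private.

\begin{theorem}\label{thm:lower}
Suppose that a nonempty set $I$ is shattered with margin $\alpha>0$ by datasets $x_\sigma\in B(x,|I|/(8\eps))$, and let $\A$ be $\eps$-KL-private. Then on some $x_\sigma$, the expected fraction of queries in $I$ that $\A$ answers with error at least $\alpha$ is more than $1/4$.
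\end{theorem}
\begin{proof}
Let $\sigma$ be uniform and $y=\A(x_\sigma)$. The mutual information between $\sigma$ and $y$ is at most $\E_\sigma D_{\mathrm{KL}}(\A(x_\sigma)\,\|\,\A(x))\le|I|/8$ nats. The sign of $y_i-\theta_i$ equals $\sigma_i$ whenever query $i$ has error less than $\alpha$. If the conclusion failed, then Fano's inequality and the concavity of the binary entropy $h$ would make the mutual information at least $|I|(\ln2-h(1/4))>0.13|I|$. This is a contradiction.
\end{proof}

Together with Theorem~\ref{thm:main}, this gives a boosting theorem. Unlike the one of Dwork, Rothblum and Vadhan \cite{DRV10}, it does not ask the weak algorithm to generalize from a small sample of queries.

\begin{corollary}\label{cor:boost}
In the setting of Theorem~\ref{thm:main}, let $\alpha\ge\alpha_0$. Suppose that for every $I\subseteq[k]$ there is an $\eps$-KL-private algorithm which, on every input, answers in expectation at least three quarters of the queries in $I$ with error less than $\alpha$. Then there is an $O(\ell^{10}\eps)$-DP algorithm that answers all $k$ queries with error $O(\ell^2\alpha)$, with probability at least $1-\beta$.
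\end{corollary}
\begin{proof}
By Theorem~\ref{thm:lower}, $\sh_{8\eps}(x)\le\alpha$ for every $x$. Apply Theorem~\ref{thm:main} with privacy parameter $8C\ell^{10}\eps$.
\end{proof}

To show that some loss is necessary, we use the problem of releasing the $k$ prefix sums of a string in $\{0,1\}^k$, with $d$ the Hamming distance.

\begin{theorem}[\cite{BDL26,HL26}]\label{thm:prefix}
For fixed $\eps\in(0,1)$, every $\eps$-DP algorithm for prefix sums has expected maximum error $\Omega(\log^2k)$ on some input, even if it sees the whole string in advance.
\end{theorem}

\begin{proposition}\label{prop:gap}
Let $\eps=1/5$ and $A,B\ge1$. Suppose that an $\eps$-DP algorithm for prefix sums has error at most $A(\sh_{\eps/B}(x)+1/\eps)$ with probability at least $3/4$ on every input $x$. Then $AB=\Omega(\log k)$.
\end{proposition}
\begin{proof}
We first bound the shattering radius. Let $\eta>0$ and $h=\lceil2\ln(2k+1)/\eta\rceil$. For $x'\in B(x,D/\eta)$, follow the difference between the prefix sums of $x'$ and $x$. Each time it has moved by $h$ since the last record, record the position and the direction. There are at most $(2k+1)^{D/(\eta h)}<2^D$ possible records, and strings with the same record have prefix sums within $2h$ of each other. So no $D$ queries are shattered in this ball with margin greater than $h$. Hence $\sh_\eta(x)\le h$, and the algorithm has error at most $a=O(AB\log k)$ with probability at least $3/4$.

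Now reweight its output distribution on $x$ by $e^{-\eps\|y-f(x)\|_\infty}$ and normalize. The resulting algorithm is $4\eps$-DP. Its error exceeds $a+t$ with probability at most $e^{-\eps t}$, so its expected error is at most $a+1/\eps$. Theorem~\ref{thm:prefix} gives $a=\Omega(\log^2k)$.
\end{proof}

\section*{Declaration of AI Use}
The results and the text of this paper were produced by an AI system.

\appendix
\section{Proof of the Expander Lemma}\label{app:exp}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Split the right side into $L$ blocks of size $C_1s$. Give each left vertex one independent and uniformly random neighbor in each block.

Fix a set of $a\le2s$ left vertices, and reveal its $La$ choices one at a time. Given the earlier choices, each choice repeats one of them with probability at most $2s/(C_1s)=2^{-32}$. So the probability of more than $La/16$ repeats is at most $2^{La}\cdot2^{-32La/16}=2^{-La}$.

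By a union bound, some set violates the lemma with probability at most $\sum_{a\ge1}k^a2^{-La}\le\sum_{a\ge1}4^{-a}<1$.
\end{proof}

\end{document}
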